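# Nilfactors are topologically characteristic for polynomial orbits of nilpotent group actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a finitely generated nilpotent group act minimally on a compact metric space. We prove that the maximal pro-nilfactor is a topological characteristic factor for every finite family of polynomial sequences whose pairwise quotients generate transitive subgroups. For $\mathbb Z^D$-actions this gives the topological Berend–Bergelson criterion for all polynomial iterates, which answers a question of Donoso, Koutsogiannis and Sun and proves a conjecture of Álvarez. It also shows that totally minimal homeomorphisms generating a nilpotent group of any step are jointly transitive along independent polynomials.

## 1. Introduction

Throughout, $G$ is a finitely generated torsion-free nilpotent group acting minimally on a compact metric space $X$. The action need not be faithful, so every minimal action of a finitely generated nilpotent group is included. Let $\pi_\infty:X\to X_\infty$ be the largest factor that is an inverse limit of nilsystems.

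A *polynomial* is a map $g(n)=a_1^{p_1(n)}\cdots a_m^{p_m(n)}$ from $\mathbb Z^u$ to $G$, where the $p_i$ are integer-valued polynomials. Given polynomials $g_0,\dots,g_d$, put
$$R(U_0,\dots,U_d)=\{n\in\mathbb Z^u:\ g_0(n)^{-1}U_0\cap\dots\cap g_d(n)^{-1}U_d\ne\emptyset\}.$$
We call $g_1,\dots,g_d$ *jointly transitive* if $\{(g_1(n)x,\dots,g_d(n)x):n\in\mathbb Z^u\}$ is dense in $X^d$ for a residual set of $x$. By Baire's theorem this means that, with $g_0=e$, the set $R(U_0,\dots,U_d)$ is nonempty for all nonempty open $U_i$.

Glasner and Liu [GL], motivated by joint transitivity, ask which structure is shared by commuting minimal actions. They show that the Furstenberg towers can differ, whereas the pro-nilfactors agree by a theorem of Shao and Xu. We show that the pro-nilfactor governs all polynomial orbits whose pairwise quotients generate transitive groups.

### Previous results

* **One transformation.** Following Glasner [G], Glasner, Huang, Shao, Weiss and Ye [GHSWY] proved that $X_\infty$ is characteristic for $T^n,\dots,T^{dn}$. Qiu [Q] and Huang, Shao and Ye [HSY2] extended this to polynomials. A return-time form is proved in [GKLMRR], and finite-step refinements in [YY, Ko]. For product systems see [WY].
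* **Commuting transformations.** Donoso, Koutsogiannis and Sun [DKS] proved the topological analogue of the Berend–Bergelson criterion [BB] for linear iterates, and asked for a polynomial version. Glasner and Liu [GL] showed that the difference condition in this criterion is automatic in point-distal systems. Álvarez [Á] treated $T_i^{p_i(n)}$ with transitive $T_i$ and polynomials of distinct degrees. He conjectured the same criterion for pairwise independent polynomials.
* **Nilpotent groups.** Huang, Shao and Ye [HSY1] proved joint transitivity when every nontrivial group element is minimal and weakly mixing.
* **Ergodic analogues.** Koutsogiannis, Kuca and Sun [KKS] proved the polynomial joint ergodicity criterion for $\mathbb Z^D$-actions. For nilpotent groups they identified characteristic factors for 2-step groups and distinct degrees. They conjectured that totally ergodic transformations generating a nilpotent group of any step are jointly ergodic along independent polynomials.

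### New results

Call a subgroup of $G$ *ample* if it has finite index in a subgroup that acts topologically transitively on $X$. For $i\neq j$, let $G_{ij}$ be generated by the elements $v(n)^{-1}v(n')$, where $v=g_jg_i^{-1}$.

**Theorem A.** *Suppose that all $G_{ij}$ are ample. Let $\pi:X\to Y$ be any factor map through which $\pi_\infty$ factors.*

1. *Let $U_0,\dots,U_d\subset X$ be open and put $V_i=\operatorname{int}\pi(U_i)$. If $R(V_0,\dots,V_d)$ is nonempty, then $R(U_0,\dots,U_d)$ is syndetic. Moreover, $R(V_0,\dots,V_d)\setminus R(U_0,\dots,U_d)$ is not piecewise syndetic.*
2. *If $g_0=e$ and $\pi$ is open, then for a residual set of $x$ the closure of $\{(g_i(n)x)_{i\ge1}\}$ in $X^d$ is the full preimage of the closure of $\{(g_i(n)\pi x)_{i\ge1}\}$ in $Y^d$.*
3. *If $g_0=e$, then $g_1,\dots,g_d$ are jointly transitive on $X$ if and only if they are jointly transitive on $X_\infty$.*

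No individual element of $G$ is assumed to be transitive. Every factor map between minimal metric systems becomes open after almost one-to-one extensions, so (2) is the characteristic factor property of [GHSWY]. For $G=\mathbb Z$ the hypothesis holds whenever the differences are nonconstant, and we recover the theorems on $X_\infty$ in [GHSWY, Q, GKLMRR]. We do not bound the step of the nilfactor.

A sequence of homeomorphisms is *transitive* if, for all nonempty open $U,V$, one of its terms sends a point of $U$ into $V$.

**Theorem B.** *For $G=\mathbb Z^D$ and arbitrary polynomials $g_1,\dots,g_d$, the following are equivalent.*

(a) *They are jointly transitive.*

(b) *Each $g_ig_j^{-1}$ with $i\ne j$ is transitive on $X$, and $g_1\times\dots\times g_d$ is transitive on $X^d$.*

(c) *With $g_0=e$, all $G_{ij}$ are ample, and $g_1,\dots,g_d$ are jointly transitive on the maximal equicontinuous factor.*

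*If $X$ is point-distal, the first condition in (b) follows from the second.*

The equivalence of (a) and (b) answers the question of [DKS]. If $g_i=T_i^{p_i}$ with transitive $T_i$ and pairwise independent $p_i$, then $G_{ij}$ has finite index in $\langle T_i,T_j\rangle$, where $T_0=e$. So (c) gives Álvarez's conjecture: in this case joint transitivity is equivalent to transitivity of the product.

**Theorem C.** *Let $T_1,\dots,T_d$ be totally minimal homeomorphisms of $X$ that generate a nilpotent group. Let $p_1,\dots,p_d$ be integer polynomials such that no nontrivial linear combination of them is constant. Then $T_1^{p_1(n)},\dots,T_d^{p_d(n)}$ are jointly transitive.*

This is the topological counterpart of the conjecture in [KKS].

**Corollary D.** *If $(X,G)$ is weakly mixing, then $g_1,\dots,g_d$ are jointly transitive if and only if all $G_{ij}$, with $g_0=e$, are transitive.*

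Necessity is clear, and sufficiency is Theorem A(3), because $X_\infty$ is trivial. In particular, the hypothesis of Theorem A cannot be weakened for weakly mixing actions.

### Method

We compare two topologies on $\mathbb Z^r\times G$. One comes from nilsystems, and a finer one also records polynomial orbits in $X$. Theorem A reduces to showing that certain sets, once dense in the first topology, are dense in the second. We prove this by descending induction on a subgroup under which the set is invariant up to nil conditions. Section 4 treats transitive subgroups, and Section 5 carries out the induction.

We use Bergelson's PET induction [B], colour focusing [BL, W], and a covering argument modelled on [HSY1]. Enlarging the invariance group of a dual object is in the spirit of the seminorm smoothing of Frantzikinakis and Kuca [FK].

## 2. Tools

Fix a Mal'cev basis $e_1,\dots,e_D$ of $G$. Put $G_j=\langle e_j,\dots,e_D\rangle$, so that $[G,G_j]\subset G_{j+1}$. This identifies $G$ with $\mathbb Z^D$, and polynomials are exactly the maps with polynomial coordinates. They are closed under products, inverses and powers with integer-valued polynomial exponents. A polynomial with values in a subgroup $H$ is a polynomial in $H$.

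Write $[s]=\{1,\dots,s\}$ and $n_\alpha=\sum_{i\in\alpha}n_i$. A subset of $\mathbb Z^m$ is $\mathrm{IP}^*_s$ if, for all $n_1,\dots,n_s$, it contains some $n_\alpha$ with $\alpha\neq\emptyset$.

### 2.1. Nilsystems

We use the following known facts.

**(F1)** [HKM, SY, GGY, GMV] A minimal metric action of a finitely generated group has *order $s$* if it is an inverse limit of $s$-step nilsystems. Factors of such actions have order $s$. Let $Y$ be a minimal $\mathbb Z^m$-system and $Y_s$ its largest factor of order $s$. Then $y,y'$ have the same image in $Y_s$ if and only if $(y,y',\dots,y')$ is a limit of configurations $(n_\alpha z)_{\alpha\subset[s+1]}$. In that case one can take $z=y$.

**(F2)** [Au, L1, L2] Nilsystems are distal, and their orbit closures are nilsystems. Let $Y$ be a distal $\Gamma$-system and $x$ a point of another $\Gamma$-system. The elements of $\beta\Gamma$ fixing $x$ act on $Y$ as a group. If $x$ is minimal, then every $(x,y)$ is minimal, and its orbit closure projects openly onto that of $x$.

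The next lemma is the standard linearization of polynomial orbits; compare [L1] and [GTZ, Appendix C].

**Lemma 2.1.** *Let $\Gamma$ be a finitely generated torsion-free nilpotent group, identified with $\mathbb Z^m$ by Mal'cev coordinates. The following classes of maps from $\Gamma$ to compact metric spaces coincide:*

(a) *continuous images of orbits $\gamma\mapsto\gamma y$ in $\Gamma$-nilsystems;*

(b) *continuous images of maps $\gamma\mapsto P(\gamma)\Lambda$, where $\Lambda$ is a lattice in a connected simply connected nilpotent Lie group $L$ and $\log P$ is a real polynomial map.*

Here the continuous function need only be defined on the closure of the image.

*Proof.* Every nilmanifold embeds in one as in (b) in such a way that translations extend [L1, §1.11]. So (a) implies (b).

Conversely, give the Lie algebra of $L$ the rational structure defined by $\Lambda$. Right translations act locally unipotently on polynomial functions on $\Gamma$. Hence $\log P$ lies in a finite-dimensional, rational, translation-invariant Lie algebra $\mathfrak w$ of polynomial maps $\Gamma\to\operatorname{Lie}(L)$. The $\Lambda$-valued maps form a lattice $\tilde\Lambda$ in $\tilde L=\exp\mathfrak w$. Thus
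$$\tilde L/\tilde\Lambda=(\tilde L\rtimes\Gamma)/(\tilde\Lambda\rtimes\Gamma)$$
is a $\Gamma$-nilsystem. Evaluation at the identity sends $\gamma\cdot P\tilde\Lambda$ to $P(\gamma)\Lambda$. ∎

We call these maps *nilmaps*, and the topology they generate the *nil topology*. By (b), both notions depend only on the coordinates, and a polynomial map followed by a nilmap is a nilmap. Also by (b), an injective affine map $\mathbb Z^m\to\mathbb Z^m$ sends nil-open sets to nil-open sets.

**Lemma 2.2.** *For a nilmap $\zeta$ on $\mathbb Z^m$ and $\varepsilon>0$, there is $s$ such that $\{n:\operatorname{dist}(\zeta(v+n),\zeta(v))<\varepsilon\}$ is $\mathrm{IP}_s^*$ for every $v$.*

*Proof.* We may assume that $\zeta$ is an orbit in a minimal $t$-step nilsystem. By (F1) and compactness, if the points $n_\alpha z$ with $\emptyset\ne\alpha\subset[t+1]$ are close enough to each other, then they are within $\varepsilon$ of $z$. Colour $n$ by the cell of a fine finite partition containing $\zeta(v+n)$, and apply the finite unions theorem. ∎

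### 2.2. Coverings

Let a group act on a set. A subset is *syndetic* if finitely many of its translates cover the set.

**Lemma 2.3.**

(a) *If $B\subset E$ and $B$ is syndetic, there are $\sigma_1,\dots,\sigma_m$ with*
$$\emptyset\ne\bigcap_\nu\sigma_\nu^{-1}E\subset\bigcup_\nu\sigma_\nu^{-1}B.$$

(b) *If $A\neq\emptyset$ has syndetic complement, then some nonempty finite intersection of translates of $A$ is disjoint from $A$.*

*Proof.* (a) Take a finite cover by sets $\sigma^{-1}B$, and a maximal subfamily for which the sets $\sigma^{-1}E$ have a common point. Any common point lies in some member of the cover. By maximality, that member belongs to the subfamily.

(b) Take a minimal finite family of translates of $A$ with empty intersection, and translate one member to $A$. ∎

### 2.3. PET induction

Let $\mathcal U$ be the group of polynomials $g(k,n)$ with $g(k,0)=e$. Here $n\in\mathbb Z^u$, and $k$ consists of finitely many *parameters* from a list $k_1,k_2,\dots$. Well-order the monomials by comparing their $n$-parts lexicographically, and then their $k$-parts lexicographically, with later parameters dominating.

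If the first nonzero coordinate of $g$ is the $j$-th, define
$$w(g)=(D-j,\ \text{leading monomial of that coordinate}).$$
Order these pairs lexicographically, and let $w(e)$ be smaller than all of them. Then $w(g'g^{-1})$ is an ultrametric with well-ordered values.

A *derivative* of $g$ is a polynomial
$$\tilde g(k,n)=c^{-1}g(k+b,l)^{-1}g(k+b,n+l)\,c,$$
where $b$ is an integer vector and $l,c$ are polynomials in the parameters. The first nonzero coordinate keeps its leading term, so
$$w(\tilde gg^{-1})<w(g)\qquad(g\ne e).\tag{2.1}$$

For subgroups $\mathcal U_0\lhd\mathcal U_1\le\mathcal U$, define $w$ on $\mathcal U_1/\mathcal U_0$ by minimizing over the coset. A finite set $S'$ is a *reduction* of $S$ at $g_1\in S$ if every $g'\in S'$ satisfies $w(g'g^{-1})<w(gg_1^{-1})$ for some $g\in S$. By (2.1), we obtain a reduction by replacing each $vg_1\in S\setminus\{g_1\}$ by finitely many $\tilde vg_1$ and deleting $g_1$. This also holds in a quotient when the derivatives used respect its cosets.

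**Lemma 2.4.** *Suppose a property of finite subsets of $\mathcal U_1/\mathcal U_0$ holds for $\emptyset$. Suppose it holds for $S$ whenever, for some $g_1\in S$, it holds for all reductions of $S$ at $g_1$. Then it holds for all finite sets.*

*Proof.* Divide $S\setminus\{g_1\}$ into *branches* by the relation $w(g'g^{-1})<w(gg_1^{-1})$, and call $w(gg_1^{-1})$ the height of the branch. Order pairs $(S,g_1)$ by the number of branches of each height, comparing greater heights first. This order is well founded.

Take a least pair for which $S$ fails the property. Some reduction $S'\neq\emptyset$ at $g_1$ also fails it. Let $g_1'\in S'$ be nearest to $g_1$, at distance $\rho$. At heights above $\rho$, the pair $(S',g_1')$ has no more branches than $(S,g_1)$. At height $\rho$ it has fewer, because the branch near $g_1'$ is lost. This is a contradiction. ∎

### 2.4. A Hales–Jewett lemma

We need a version of the nilpotent Hales–Jewett theorem [BL] with control on the coordinate axes. For a polynomial $q(k,n_1,\dots,n_N)$, let $q|_i$ be obtained by setting $n_{i'}=0$ for all $i'\ne i$. For a finite nonempty $F\subset\mathcal U$, an *$F$-line* $(\alpha,q)$ is a set
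$$\{g(k,n_\alpha)\,q:\ g\in F\},$$
where $\emptyset\ne\alpha\subset[N]$ and
$$q|_i=e\ \ (i\in\alpha),\qquad q|_i\in F\ \ (i\notin\alpha).\tag{2.2}$$

**Lemma 2.5.** *For every $F$ and $M$ there are $N$ and finitely many $F$-lines such that every $M$-colouring of the polynomials in $(k,n_1,\dots,n_N)$ makes one of these lines monochromatic.*

*Proof.* The case $|F|=1$ is trivial. By Lemma 2.4 we may fix $g_1\in F$ and assume the result, for every $M$, for all nonempty reductions at $g_1$. Suppress $k$, and put $V=\{gg_1^{-1}:g\in F,\ g\ne g_1\}$.

Call $p$ a *word* if $p(0)=e$ and $p|_i\in F$ for all $i$. If $p|_i=g_1$ for all $i\in\alpha$, the *fan* $(\alpha,p)$ is the set $\{v(n_\alpha)p:v\in V\}$. The fan $(\emptyset,p)$ is $\{p\}$. For $\alpha\ne\emptyset$, the fan together with $p$ is a line.

We prove the following by induction on $s$. There are finitely many lines and words such that, for each $M$-colouring, either one of the lines is monochromatic, or one of the words has $s$ monochromatic fans with nonempty index sets and distinct colours. The case $s=0$ is trivial, and $s=M+1$ is the lemma.

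Given the data for $s$, add all lines formed from fans of these words. If no line is monochromatic, then $(\emptyset,p)$ is an $(s+1)$-st fan with a new colour. Let $Q$ be the union of all the lines and fans. Treat the old variables $n_1,\dots,n_N$ as parameters, and let $F'$ consist of all
$$p^{-1}v(n_\alpha)^{-1}v(n_\alpha+n)\,p\,g_1(n),$$
where $p$ is one of the words, $\alpha\subset[N]$ and $v\in V$. This is a reduction of $F$.

Given a colouring $\chi$, colour $y$ by the tuple $(\chi(xy))_{x\in Q}$. Among finitely many $F'$-lines in new variables, one line $(\beta,q')$ is monochromatic. Let $y$ be one of its points, and apply the statement for $s$ to the colouring $x\mapsto\chi(xy)$.

If we get a line $(\alpha,q)$, then $(\alpha,qy)$ is $\chi$-monochromatic. Otherwise we get $s+1$ fans $(\alpha,p)$ of distinct colours. Put $p'=p\,g_1(n_\beta)q'$. Then $v(n_{\alpha\cup\beta})p'=v(n_\alpha)p\,y'$ for a point $y'$ of $(\beta,q')$. So the fans $(\alpha\cup\beta,p')$ are monochromatic, with these same colours.

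The axis conditions hold for two reasons: $y$ and $q'$ become $e$ when the new variables vanish, and members of $F'$ become members of $F$ when the old variables vanish. ∎

## 3. Two topologies

The group $G$ has countably many subgroups. We can therefore fix $x_0\in X$ such that every point of $Gx_0$ has a dense orbit under every transitive subgroup.

Let $\Omega_r=\mathbb Z^r\times G$, with points $\omega=(k,\gamma)$. We write $c\omega=(k,c(k)\gamma)$ for a polynomial $c$, and denote points of $\Omega_{r+u}$ by $(\omega,n)$.

The sets $\{(k,\gamma):g(k)\gamma x_0\in V\}$, with $g$ a polynomial and $V\subset X$ open, generate the *$X$-open* sets. The unqualified words *open* and *dense* refer to the topology generated by the $X$-open and the nil-open sets. A set is *dense in $Z$*, or *nil-dense in $Z$*, if it meets every nonempty open, or nil-open, subset of $Z$.

A *substitution* is a map $\Omega_{r'}\to\Omega_r$ of the form $(k',\gamma)\mapsto(\phi(k'),c(k')\gamma)$, with $\phi$ and $c$ polynomial. Substitutions are continuous in both topologies. A projection $\operatorname{pr}$ that forgets parameters is also open in both, since the projection of a set is the union of its slices. In particular, preimages of nil-dense sets under projections are nil-dense.

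Let $\mathcal G_r$ be the group of maps $\sigma(k,\gamma)=(k+b,c(k)\gamma)$, and write $b=b(\sigma)$. Translates and syndeticity in $\Omega_r$ refer to $\mathcal G_r$.

If $A$ is nil-dense in a nil-open set $Z$, we *complete $A$ outside $Z$* by adding the complement of the nil-closure of $Z$. The result is nil-dense in $\Omega_r$ and has the same intersection with $Z$. This lets us apply global density statements inside $Z$.

**Proposition 3.1.** *Let $B\subset\Omega_r$ be nonempty and open.*

(a) *$B$ is syndetic. Consequently, $B$ is nil-dense in some nonempty nil-open set.*

(b) *For every nonzero $P\in\mathbb C[k]$ there are finitely many $\sigma_i\in\mathcal G_r$ such that $\bigcup_i\sigma_i^{-1}B$ contains a nonempty nil-open set and $P(b(\sigma_i)-b(\sigma_{i'}))\ne0$ for $i\ne i'$.*

*Proof.* Write $n$ for $k$. We may assume that
$$B=Z\cap\{(n,\gamma):g(n)\gamma x_0\in V_g\text{ for all }g\in S\},\tag{3.1}$$
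where $Z$ is nil-open, $S$ is finite and $g(0)=e$ for $g\in S$. We apply Lemma 2.4 to $S$. If $S=\emptyset$, then (b) is trivial, and syndeticity follows from Lemma 2.1 for $\mathbb Z^r\times G$ and (F2).

Fix $g_1\in S$. After translating $B$ we may assume $g_1=e$. Let $\hat B$ be obtained by omitting the condition for $g_1$. Let $B_1\subset E$ be the projections of $B$ and $\hat B$ to $G$. Then $B=\hat B\cap(\mathbb Z^r\times B_1)$, and $B_1$ is syndetic in $G$ by (F2).

Lemma 2.3(a) gives $c_\nu\in G$ with $\emptyset\neq\bigcap c_\nu^{-1}E\subset\bigcup c_\nu^{-1}B_1$. For $\tau_\nu(n,\gamma)=(n+l_\nu,c_\nu\gamma)$ we obtain
$$B^*:=\bigcap_\nu\tau_\nu^{-1}\hat B\ \subset\ \bigcup_\nu\tau_\nu^{-1}B.$$
The set $B^*$ is nonempty whenever $(l_\nu)$ lies in the nonempty set
$$\Lambda=\{(l_\nu):\text{ there is }\gamma\text{ with }(l_\nu,c_\nu\gamma)\in\hat B\text{ for all }\nu\}.$$
It has the form (3.1) for a reduction of $S$. So $B^*$ is syndetic, and hence so is $B$. The second assertion of (a) follows because a finite union of nowhere dense sets is nowhere dense.

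For (b) we run the same induction. The set $\Lambda\times G$ is open, so $\Lambda$ is syndetic by (a), and hence Zariski dense. Choose $(l_\nu)\in\Lambda$ with $P(l_\nu-l_{\nu'})\ne0$ for $\nu\ne\nu'$. Apply (b) to $B^*$ and the polynomial $\prod_{\nu,\nu'}P(b+l_\nu-l_{\nu'})$, obtaining maps $\sigma_i$. The maps $\tau_\nu\sigma_i$ work for $B$ and $P$. ∎

Call $R\subset\mathbb Z^m$ a *return set* if $R\times G$ is open. Equivalently, $R$ is the projection to $\mathbb Z^m$ of an open subset of $\Omega_m$. Return sets form a translation-invariant topology containing the nil topology. Nonempty return sets are syndetic by Proposition 3.1.

**Proposition 3.2.** *A nil-dense return set meets every nonempty return set.*

*Proof.* We first show that a return set $R$ containing $0$ is $\mathrm{IP}_s^*$ for some $s$. It contains the projection of a set (3.1) with $S\neq\emptyset$ that contains a point $(0,\gamma_0)$. We may take $Z=\{\operatorname{dist}(\zeta,\zeta(0,\gamma_0))<2\varepsilon\}$ for a nilmap $\zeta$. Put
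$$W=\Big\{\gamma:\ \gamma x_0\in\bigcap_gV_g,\ \ \operatorname{dist}(\zeta(0,\gamma),\zeta(0,\gamma_0))<\varepsilon\Big\}.$$
Cover $G$ by finitely many sets $c^{-1}W$, and let $t$ be given by Lemma 2.2 for $\zeta$ and $\varepsilon$.

Apply Lemma 2.5 to the polynomials $c^{-1}g(n^\beta)c$ in the variable $(n^1,\dots,n^t)$, where $g\in S$, $\beta\subset[t]$ and $n^\beta=\sum_{\mu\in\beta}n^\mu$. Given $Nt$ vectors $n_i^\mu$, colour a polynomial by an index $c$ such that its value lies in $c^{-1}W$. A monochromatic line $(\alpha,q)$ of colour $c$ gives a point $\gamma=cq$ with $g(n_\alpha^\beta)\gamma\in W$ for all $g$ and $\beta$. In particular $\gamma\in W$. By the choice of $t$, some $\beta\ne\emptyset$ has $(n_\alpha^\beta,\gamma)\in Z$. Then $n_\alpha^\beta\in R$, so $R$ is $\mathrm{IP}^*_{Nt}$.

Now suppose that $R$ and $R'$ are disjoint return sets, that $R$ is nil-dense, and that $v\in R'$. For finite $F\subset R$ and $F'\subset R'$, the set
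$$\{n:F+n\subset R,\ F'+n\subset R'\}$$
is a nonempty return set, so it is syndetic. By compactness, a minimal subshift $Y$ of the orbit closure of $1_R$ contains a point $y$ that equals $1$ on $R$ and $0$ on $R'$.

Choose $s\geq 1$ such that $R'-v$ is $\mathrm{IP}^*_{s+1}$, and let $U=\{z\in Y:z(0)=1\}$. The image of $U$ in $Y_s$ is closed. It is dense because $R$ is nil-dense. So $vy$ has the same image as a point of $U$. By (F1) there are $n_1,\dots,n_{s+1}$ with $y(v+n_\alpha)=1$ for all $\alpha\ne\emptyset$. But some $v+n_\alpha$ lies in $R'$, a contradiction. ∎

## 4. Sets that are tame for a transitive subgroup

A subset of $\Omega_{r+s}$ is *split over $\Omega_r$* if it is a union of sets
$$\{(\omega,l)\in Z:\omega\in B\},$$
with $Z$ nil-open and $B\subset\Omega_r$ open. A polynomial $h(k,l)$ *splits* $A\subset\Omega_r$ if $\{(\omega,l):h(k,l)\omega\in A\}$ is split over $\Omega_r$. This expresses invariance under $h$ up to nil conditions. The following properties are immediate from Section 2.1.

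* **(S1)** The sets split by $h$ include the nil-open sets, and are closed under unions and finite intersections.
* **(S2)** If $h$ splits $A$, so does $h(k,\phi(k,l'))c(k)$ for polynomial $\phi,c$. We may also add parameters to $k$ and let $\phi,c$ depend on them.
* **(S3)** If $C\geq1$ and $h(k,l_0+Cl)$ splits $A$ for every $l_0$, then $h$ splits $A$.

For a polynomial $a(k)$ and a nil-open set $Z\subset\Omega_{r+1}$, put
$$A^{a,Z}=\{\omega:\ (\omega,t)\in Z\text{ and }a^t\omega\in A\text{ for some }t\in\mathbb Z\}.$$

**Lemma 4.1.** *If $A$ is nil-dense, then $A^{a,Z}$ is nil-dense in $\operatorname{pr}Z$. If $a^mha^{-m}$ splits $A$ for every $m\in\mathbb Z$, then $a^th(k,l)$, with extra variables $(t,l)$, splits $A^{a,Z}$.*

*Proof.* The first assertion holds because $(\omega,t)\mapsto a^t\omega$ is an open map for the nil topologies. For the second, $a^th\omega\in A^{a,Z}$ if and only if, for some integer $m$,
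$$(a^th\omega,m-t)\in Z\quad\text{and}\quad(a^mha^{-m})a^m\omega\in A.$$
For each fixed $m$ this defines a split set. ∎

For a subgroup $H\le G$, call $A$ *$H$-tame* if every polynomial with values in $H$ splits $A$. Such a set is open.

**Lemma 4.2.** *Let $A$ be $H$-tame and let $W_0\subset A$ be nonempty and open. There are a nonempty open $W\subset W_0$, an $X$-open $B\supset W$, a nilmap $\zeta$ on $\Omega_r\times H$ and $\varepsilon>0$ such that, for $h,h'\in H$,*
$$\omega\in W,\quad h\omega\in B,\quad h'\omega'\in B,\quad\operatorname{dist}(\zeta(\omega,h),\zeta(\omega',h'))<\varepsilon\quad\Longrightarrow\quad\omega'\in A.$$

*Proof.* Let $\mathcal P$ be the countable group of polynomials $\mathbb Z^r\to G$. Define $\rho:\Omega_r\to X^{\mathcal P}$ by $\rho(k,\gamma)=(g(k)\gamma x_0)_g$. This map induces the $X$-open sets, and it is equivariant for the action $(hx)_g=x_{gh}$.

Fix $\omega_0\in W_0$. Use tameness at the point $(\omega_0,e)$, absorb all nil conditions into the set $Z$, and change variables by $(\omega,h)\mapsto(h\omega,h^{-1})$. Then apply Lemma 2.1 to the group $\mathbb Z^{r+D}\times H$. We obtain an $H$-nilsystem $Y$, a nilmap $\zeta(\omega,h)=h\theta(\omega)\in Y$, and open sets $U\ni\rho(\omega_0)$ and $O\ni\theta(\omega_0)$ with the following property. For $\Phi=(\rho,\theta)$ and $\tilde A=H(U\times O)$,
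$$\Phi(\omega)\in\tilde A\ \Longrightarrow\ \omega\in A.$$

On $L=\overline{\Phi(W_0)}$ the map $\xi\mapsto\overline{H\xi}$ is lower semicontinuous. So it has a continuity point $\xi_0=(x,y)\in L\cap(U\times O)$. Let $Q=\overline{H\xi_0}\cap(\{x\}\times Y)$. By (F2), the orbit closure of each point of $Q$ contains $\xi_0$. Hence $Q\subset\tilde A$. Choose $\varepsilon$ so that the $2\varepsilon$-neighbourhood of $Q$, in the maximum metric, lies in $\tilde A$.

By continuity and compactness there is $0<\delta<\varepsilon$ with the following property. If $\xi\in L$ is $\delta$-close to $\xi_0$, and the first coordinate of $h\xi$ is $\delta$-close to $x$, then $h\xi$ is $\varepsilon$-close to $Q$. Put
$$W=\{\omega\in W_0:\operatorname{dist}(\Phi\omega,\xi_0)<\delta\},\qquad B=\{\omega:\operatorname{dist}(\rho\omega,x)<\delta\}.$$
Under the stated hypotheses, $h\Phi(\omega)$ is $\varepsilon$-close to $Q$, so $h'\Phi(\omega')$ is $2\varepsilon$-close to $Q$. Thus $\Phi(\omega')\in\tilde A$. ∎

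**Proposition 4.3.** *If $H$ is transitive on $X$, then every $H$-tame nil-dense set $A\subset\Omega_r$ is dense.*

*Proof.* Suppose not. By Proposition 3.1 and Lemma 2.3(b), there is a nonempty finite intersection $A'=\bigcap_i\sigma_i^{-1}A$ disjoint from $A$. We argue, for all $r$ at once, by induction on the least index $j$ with $G_j\subset H$.

Suppose first that $H=G$. In the split set $\{(k,h,\gamma):(k,h\gamma)\in A\}$ put $h=g\gamma^{-1}$. This changes only the nil conditions, and shows that $\{(k,g,\gamma):(k,g)\in A\}$ is open in $\Omega_{r+D}$. So $A$ is a return set in $\mathbb Z^{r+D}$. The same holds for $A'$, which contradicts Proposition 3.2.

Now let $G_{j+1}\subset H$, put $a=e_j$, and assume the result for $H^+=\langle a\rangle H$ and for $G$. All conjugates of $a$ normalize $H$.

*Step 1: cubes in the direction $a$.* Every polynomial in $H^+$ has the form $a^{t(k,l)}h(k,l)$ with $h$ in $H$. By Lemma 4.1 and the induction hypothesis, $E^{a,Z}$ is dense in $\operatorname{pr}Z$ for every $H$-tame nil-dense set $E$. Induction on $s$ now shows that
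$$A_s=\{(\omega,l)\in\Omega_{r+s}:a^{l_\alpha}\omega\in A\text{ for all }\alpha\subset[s]\}$$
is $H$-tame and nil-dense. For an open set $W$ put
$$C_s=\{(\omega,l):\omega\in W,\ a^{l_\alpha}\omega\in A\text{ for all }\emptyset\ne\alpha\subset[s]\}.$$
This set is defined by the conditions $(\omega,l_{<s})\in C_{s-1}$ and $a^{l_s}(\omega,l_{<s})\in A_{s-1}$. So, again by induction, $C_s$ meets every nil-open set that meets $W\times\mathbb Z^s$.

*Step 2: choice of $W$ and $s$.* Applying Lemma 4.2 successively for each $i$, we get a nonempty open $W\subset A'$ such that its conclusion holds for every $\sigma_iW$, with data $B_i,\zeta_i,\varepsilon$. Put $\omega_i=\sigma_i\omega$ and $a_i=\sigma_ia\sigma_i^{-1}$. Each $a_i$ is a polynomial whose values are conjugates of $a$; we evaluate it at the parameter of $\omega_i$. The map
$$(\omega,(h_i)_i,t)\longmapsto\big(\zeta_i(a_i^t\omega_i,\ a_i^th_ia_i^{-t})\big)_i\qquad(h_i\in H)\tag{4.1}$$
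is a nilmap. Take $s$ from Lemma 2.2 for this map and $\varepsilon$.

*Step 3: the contradiction.* Let $E=\{(\omega,l):a^{l_\alpha}\omega\in W\text{ for all }\alpha\subset[s]\}$. It is nonempty and open, so it is nil-dense in a nonempty nil-open set $Z$. The $G$-invariant open set $GE$ is $G$-tame, hence dense in $Z$. By Step 1, the open set $C_s\cap Z$ is nonempty. So there is a point $(\omega,l)\in C_s\cap GE$.

Thus some point with the same parameter as $\omega_i$ is sent into $B_i$ by all the maps $a_i^{l_\alpha}$. Since $B_i$ is $X$-open, the choice of $x_0$ gives $h_i\in H$ with
$$a_i^{l_\alpha}h_i\omega_i\in B_i\qquad\text{for all }\alpha\subset[s].$$
Choose $\alpha\ne\emptyset$ such that the values of (4.1) at $t=l_\alpha$ and at $t=0$ are $\varepsilon$-close. Lemma 4.2, with $h'=a_i^th_ia_i^{-t}$, gives $a_i^t\omega_i\in A$ for all $i$. That is, $a^t\omega\in A'$. But $(\omega,l)\in C_s$ gives $a^t\omega\in A$, a contradiction. ∎

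## 5. The main induction

A *letter* is a polynomial $g(k,n)=c(k)^{-1}p(n)c(k)$, where $p(0)=e$ and the values of $p$ generate an ample subgroup. A set $A\subset\Omega_r$ is *determined* if each of its points lies in an open set $B$ for which there is a finite nonempty set $F$ of letters such that, for all $\omega$ and $n$,
$$g(k,n)\omega\in B\text{ for all }g\in F\quad\Longrightarrow\quad\omega\in A.\tag{5.1}$$

Taking $n=0$ shows that determined sets are open. They are closed under unions, finite intersections and preimages under substitutions, and therefore under projections.

Nil-open sets are determined. Indeed, let $\zeta$ be a nilmap and let $p:\mathbb Z^D\to G$ be the coordinate map. Apply Lemma 2.2 to $(\omega,n)\mapsto\zeta(p(n)\omega)$. Then (5.1) holds for the letters $p(n_\alpha)$, $\emptyset\neq\alpha\subset[s]$, when $B$ and $A$ are the preimages of concentric balls of radii $\varepsilon$ and $2\varepsilon$.

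Call a set *good* if it is determined and nil-dense. This section proves the following theorem.

**Theorem 5.1.** *Every good set is dense.*

### 5.1. Types and blocks

Let $K=\mathbb Q(k)$, and let $\mathfrak g\supset\mathfrak g_j$ be the Lie algebras of $G$ and $G_j$ over $K$. A *type* is a $K$-subalgebra $\mathfrak h\subset\mathfrak g$. Its *jump set* is
$$\{j:\mathfrak h\cap\mathfrak g_j\ne\mathfrak h\cap\mathfrak g_{j+1}\}.$$
When parameters are added, we extend scalars without changing notation.

Let $[\mathfrak h]$ be the group of polynomials $h(k,l)$, in any extra variables $l$, such that $\log h(\cdot,l)\in\mathfrak h$ for all $l$. By clearing denominators, for each jump $j$ there is $h(k)\in[\mathfrak h]$ whose first nonzero coordinate is the $j$-th. A set is *$\mathfrak h$-tame* if every element of $[\mathfrak h]$ splits it.

Suppose $\mathfrak h\ne0$ and let $j$ be its least jump. Put $\mathfrak h'=\mathfrak h\cap\mathfrak g_{j+1}$. The $j$-th coordinate $\lambda$ is a homomorphism on $[\mathfrak h]$ with kernel $[\mathfrak h']$. A list $a_1(k),\dots,a_m(k)\in[\mathfrak h]$ is a *frame* for $A$ if
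$$a_1^{t_1}\cdots a_m^{t_m}h\quad\text{splits }A\text{ for every }h\in[\mathfrak h'].$$
Call $A$ *weakly $\mathfrak h$-tame* if it has a one-element frame $a$ with $\lambda(a)\ne0$. An $\mathfrak h$-tame set is weakly $\mathfrak h$-tame, and a weakly $\mathfrak h$-tame set is $\mathfrak h'$-tame. For $\mathfrak h=0$, both notions mean open.

For $\sigma(k,\gamma)=(k+b,c\gamma)$ write $g^\sigma=c^{-1}g(k+b,\cdot)c$, and define $\mathfrak h^\sigma$ similarly. The type $\mathfrak h^\sigma$ has the same jumps as $\mathfrak h$. If $A$ is (weakly) $\mathfrak h$-tame, then $\sigma^{-1}A$ is (weakly) $\mathfrak h^\sigma$-tame.

We prove the following statement by descending induction on $\sum_{j\in J}2^j$, for $J\subset[D]$.

> **T(J).** For every $r$ and every type $\mathfrak h$ with jump set $J$, every good weakly $\mathfrak h$-tame subset of $\Omega_r$ is dense.

Theorem 5.1 is $\mathrm T(\emptyset)$. From now on fix $J$, and put $J_j=J\cap[j,D]$. The induction hypothesis includes
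$$\mathrm T(\{i\}\cup J_i)\qquad\text{for every }i\in[D]\setminus J.\tag{5.2}$$

Let $g(k,n)$ be a polynomial with $g(k,0)=e$. A set $A\subset\Omega_{r+u}$ is an *$(\mathfrak h,g)$-block* if, for every $h(k,n,l)\in[\mathfrak h]$, the set
$$\{(\omega,n,l):(g^{-1}h\omega,n)\in A\}$$
is split over $\Omega_r$. The basic example is $\{(\omega,n):g\omega\in A_0\}$, where $A_0$ is $\mathfrak h$-tame. Substituting into the definition gives the following rules.

* **(B1)** The $(\mathfrak h,g)$-blocks include the nil-open sets and are closed under unions and finite intersections. The notion depends only on the coset $[\mathfrak h]g$.
* **(B2)** As a subset of $\Omega_{r+u}$, an $(\mathfrak h,g)$-block is $\operatorname{Ad}(g)^{-1}\mathfrak h$-tame.
* **(B3)** Its image under $(\omega,n)\mapsto(g_1\omega,n)$ is an $(\mathfrak h,gg_1^{-1})$-block. Its preimage under $\sigma\in\mathcal G_r$ is an $(\mathfrak h^\sigma,g^\sigma)$-block.
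* **(B4)** If $g$ normalizes $\mathfrak h$, then $\{(\omega,l,n):(\omega,n+l)\in A\}$ is an $(\mathfrak h,g(k,l)^{-1}g(k,n+l))$-block, with $l$ counted among the parameters.

### 5.2. Intersections of good sets

The next lemma is the only place where (5.2) is used.

**Lemma 5.2.** *Let $\mathfrak h$ have jump set $J_j$ and let $A$ be a good $(\mathfrak h,g)$-block. Suppose that $g$ takes values in $G_j$, normalizes $\mathfrak h$, is not in $[\mathfrak h]$, and satisfies*
$$g(k,n+l)\equiv g(k,l)g(k,n)\pmod{[\mathfrak h]}.$$
*Then, for every nil-open $Z$, the projection $A^+$ of $A\cap Z$ to $\Omega_r$ is dense in $\operatorname{pr}Z$.*

*Proof.* The set $A^+$ is determined and nil-dense in $\operatorname{pr}Z$. Choose $v\in\mathbb Z^u$ with $a=g(k,v)\notin[\mathfrak h]$, and let $h\in[\mathfrak h]$. We have $a^th\omega\in A^+$ if and only if $(a^th\omega,m-tv)\in A\cap Z$ for some $m\in\mathbb Z^u$. For fixed $m$,
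$$a^th=g(k,m-tv)^{-1}\,h_m\,g(k,m)\qquad\text{with }h_m\in[\mathfrak h].$$
So the block property shows that $a^th$ splits $A^+$.

Let the first nonzero coordinate of $a$ be the $i$-th, with value $q_1$. If $i\in J_j$, take $h_0(k)\in[\mathfrak h]$ whose first nonzero coordinate is also the $i$-th, with value $q_0$. Replace $a$ by $a^{q_0}h_0^{-q_1}$. This increases $i$. The new $a$ still normalizes $\mathfrak h$ and lies outside $[\mathfrak h]$, and by (S2) every $a^th$ still splits $A^+$.

Eventually $i\ge j$ and $i\notin J$. Then $A^+$ is weakly tame for the type $K\log a+(\mathfrak h\cap\mathfrak g_{i+1})$, whose jump set is $\{i\}\cup J_i$. Complete $A^+$ outside $\operatorname{pr}Z$ and apply (5.2). ∎

**Proposition 5.3.** *The following hold for $1\le j\le D+1$ and all $r$.*

$(\mathrm I_j)$ *Finitely many good sets that are weakly tame for pairwise distinct types with jump set $J_j$ have nil-dense intersection.*

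$(\mathrm{II}_j)$ *Let $\mathfrak h$ have jump set $J_j$. Let $g_1,\dots,g_d\in\mathcal U$ take values in $G_j$, normalize $\mathfrak h$, and be distinct modulo $[\mathfrak h]$. If each $A_i$ is a good $(\mathfrak h,g_i)$-block, then $\bigcap_iA_i$ is nil-dense.*

*Proof.* Statement $(\mathrm I_{D+1})$ is trivial, since there is only one type with no jumps.

**$(\mathrm I_{j+1})$ and $(\mathrm{II}_{j+1})$ imply $(\mathrm I_j)$.** There is nothing to prove unless $j\in J$. Let $A_i$ be weakly $\mathfrak h_i$-tame, and group the indices by the value of $\mathfrak h_i'$. By $(\mathrm I_{j+1})$ it suffices to treat one group, with common value $\mathfrak h'$.

Choose frames $a_i$ and replace them by polynomial powers so that all $\lambda(a_i)$ are equal and nonzero. The set $A_i\times\mathbb Z$ is a good $(\mathfrak h',a_i^t)$-block. The polynomials $a_i^ta_1^{-t}$ take values in $G_{j+1}$ and normalize $\mathfrak h'$. They are distinct modulo $[\mathfrak h']$, because the types $\mathfrak h_i=K\log a_i+\mathfrak h'$ are distinct. Now apply (B3) and $(\mathrm{II}_{j+1})$.

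**$(\mathrm I_j)$ implies $(\mathrm{II}_j)$.** Let $\mathcal U_1$ consist of the $G_j$-valued elements of $\mathcal U$ that normalize $\mathfrak h$, and let $\mathcal U_0=\mathcal U\cap[\mathfrak h]$. By Lemma 2.4 we may assume the result for all reductions at $g_1$, with any number of added parameters. By (B3) we may take $g_1=e$.

Suppose a nonempty nil-open set $Z$ misses $\bigcap A_i$. The set $A_1$ is split and meets $Z$. After shrinking $Z$, there is therefore a nonempty open $B\subset\operatorname{pr}Z$ with
$$\{(\omega,n)\in Z:\omega\in B\}\subset A_1.$$
By Proposition 3.1 and Lemma 2.3(a), there are $\sigma_\nu\in\mathcal G_r$ with
$$\emptyset\ne\bigcap_\nu\sigma_\nu^{-1}\operatorname{pr}Z\subset\bigcup_\nu\sigma_\nu^{-1}B.$$

Introduce new parameters $l_\nu\in\mathbb Z^u$, and put
$$\psi_\nu(\omega,l,n)=(\sigma_\nu\omega,n+l_\nu),\qquad A_{i\nu}=\psi_\nu^{-1}A_i.$$
The nil-open set $\bigcap_\nu\psi_\nu^{-1}Z$ is nonempty, and each of its points is sent into $Z\cap A_1$ by some $\psi_\nu$. So it misses $\bigcap_{i\ge2,\,\nu}A_{i\nu}$.

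By (B2)–(B4), $A_{i\nu}$ is $\mathfrak h^{\sigma_\nu}$-tame. Group the indices $\nu$ by this type. By $(\mathrm I_j)$, the intersection over some one group is not nil-dense. Keep only that group. After a translation we may assume that $\mathfrak h^{\sigma_\nu}=\mathfrak h$ for all its members. Each $A_{i\nu}$ is then a good $(\mathfrak h,g_{i\nu})$-block, where
$$g_{i\nu}=g_i^{\sigma_\nu}(k,l_\nu)^{-1}\,g_i^{\sigma_\nu}(k,n+l_\nu).$$
The cosets of the $g_{i\nu}$, $i\geq 2$, form a reduction at $g_1$. By (B1), we reach a contradiction once we show that the sets $A_{i\nu}$ belonging to any one coset have nil-dense intersection.

Consider a coset with at least two members. Setting $l=0$ shows that its members have distinct indices $\nu$. Hence, modulo $[\mathfrak h]$, each member $g_{i\nu}$ is independent of $l_\nu$. This says that $g_i^{\sigma_\nu}$ satisfies the congruence in Lemma 5.2. Also $g_i^{\sigma_\nu}\notin[\mathfrak h]$, since $i\geq2$.

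Use $n_\nu=n+l_\nu$ as coordinates in place of $l_\nu$. Each $A_{i\nu}$ then depends only on $\omega$ and its own variable $n_\nu$. Let $Z'$ be nonempty and nil-open, and project along one $n_\nu$, treating all other variables as parameters. By induction on the number of members, the intersection of the other members meets $\operatorname{pr}Z'$ in a nonempty open set. By Lemma 5.2, this open set meets $\operatorname{pr}(A_{i\nu}\cap Z')$. So $Z'$ meets the intersection of all the members. ∎

### 5.3. Tame sets

**Lemma 5.4.** *If $\mathfrak h$ has jump set $J$, then every good $\mathfrak h$-tame set $A$ is dense.*

*Proof.* Suppose first that $[\mathfrak h]$ contains a letter $c^{-1}pc$. The group generated by the values of $p$ has finite index in a transitive group $H$, so $\operatorname{Ad}(c)\mathfrak h\supset\log H$. Hence $cA$ is $H$-tame, and Proposition 4.3 applies.

We may therefore assume that $[\mathfrak h]$, and so every $[\mathfrak h^\sigma]$, contains no letter. Suppose that $A$ is not dense.

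*Step 1: copies of $A$ with empty intersection.* By Proposition 3.1 and Lemma 2.3(b), some nonempty determined set is disjoint from $A$. Take a nonempty $B$ and a set $F$ as in (5.1) for that set. Cover $\Omega_r$ by sets $B_\nu=\sigma_\nu^{-1}B$, $1\le\nu\le M$. Put $A_\nu=\sigma_\nu^{-1}A$ and $\mathfrak h_\nu=\mathfrak h^{\sigma_\nu}$, and replace $F$ by $\bigcup_\nu F^{\sigma_\nu}$. Then
$$g(k,n)\omega\in B_\nu\text{ for all }g\in F\quad\Longrightarrow\quad\omega\notin A_\nu.\tag{5.3}$$

Fix $g_*\in F$. In the variable $n=(n^1,\dots,n^M)$ define
$$z_\nu(k,n)=\prod_{\mu\ne\nu}g_*(k,n^\mu),\qquad F^*=\{g(k,n^\nu)z_\nu:\ g\in F,\ \nu\le M\}.$$
Apply Lemma 2.5 to $F^*$ and $M$, and write $m=(n_1,\dots,n_N)$. Let $O_\nu$ be the set of polynomials $z_\nu(k,n_\alpha)q$, where $(\alpha,q)$ runs over the resulting lines.

Given $(\omega,m)$, colour a polynomial $y$ by an index $\nu$ with $y(k,m)\omega\in B_\nu$. A monochromatic line of colour $\nu$, together with (5.3), gives $o\in O_\nu$ with $o\omega\notin A_\nu$. Thus
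$$\bigcap_\nu\ \bigcap_{o\in O_\nu}\{(\omega,m):o\omega\in A_\nu\}=\emptyset.\tag{5.4}$$

Let $o\in O_\nu$ come from $(\alpha,q)$, and let $o'\in O_{\nu'}$ with $\nu'\ne\nu$. Choose $i\in\alpha$ and set all the variables in $m$ other than $n_i^\nu$ equal to zero. By (2.2), $o$ becomes $e$ and $o'$ becomes an element of $F$. Therefore
$$o'o^{-1}\notin[\mathfrak h_\nu].\tag{5.5}$$

*Step 2: forming good blocks.* For each $\nu$ and each coset $[\mathfrak h_\nu]o$ with $o\in O_\nu$, intersect the corresponding sets in (5.4). This gives a determined $(\mathfrak h_\nu,o)$-block $C$ whose slice at $m=0$ is $A_\nu$.

We claim that all these blocks are nil-dense in one nonempty nil-open set. Let $Z$ be nil-open and meet $\{m=0\}$, and let $C$ be one of the blocks. Choose $\omega_0\in A_\nu$ with $(\omega_0,0)\in Z$. The block property gives an open $B'\ni\omega_0$ and a nil-open $Z'\subset Z$ containing $(\omega_0,0)$ such that
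$$\{(\omega,m)\in Z':o\omega\in B'\}\subset C.$$
By Proposition 3.1(a), $B'$ is nil-dense in a nonempty nil-open subset $Z_1$ of the slice of $Z'$ at $m=0$. Then $C$ is nil-dense in $\{(\omega,m)\in Z':o\omega\in Z_1\}$, and this set again meets $\{m=0\}$. Repeating for each block proves the claim.

Complete the blocks outside the resulting set. They become good blocks whose intersection is not nil-dense.

*Step 3: the contradiction.* Group the blocks by the type $\operatorname{Ad}(o)^{-1}\mathfrak h_\nu$. By (B2) and $(\mathrm I_1)$, the intersection of one group is not nil-dense. Setting $m=0$ shows that the types $\mathfrak h_\nu$ in this group have a common value $\mathfrak k$. If $o_1$ belongs to one block of the group, then all the polynomials $oo_1^{-1}$ of the group normalize $\mathfrak k$. They are distinct modulo $[\mathfrak k]$, by (5.5) and the construction of the blocks. By (B3), this contradicts $(\mathrm{II}_1)$. ∎

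### 5.4. Weakly tame sets

We now prove $\mathrm T(J)$. By Lemma 5.4 we may assume $\mathfrak h\neq0$. Suppose there is a counterexample. Keeping $r$ and $\mathfrak h$ fixed, choose a counterexample $A$ and a frame $a_1,\dots,a_m$ for which the ideal
$$I=(\lambda(a_1),\dots,\lambda(a_m))\subset\mathbb Q[k]$$
is maximal among the ideals that arise. This is possible because $\mathbb Q[k]$ is Noetherian, and $I\ne0$. We first show:

> $(*)$ If $h\in[\mathfrak h]$ and $\lambda(h(\cdot,l))\in I$ for all $l$, then $h$ splits $A$.

By interpolation in $l$, we can write $\lambda(h)=\sum_it_i(k,l)\lambda(a_i)$ with $t_i\in\mathbb Q[k,l]$. For a suitable integer $C\geq1$ and every $l_0$, the polynomials $s_i=t_i(k,l_0+Cl)-t_i(k,l_0)$ have integer coefficients. Then
$$h(k,l_0+Cl)=a_1^{s_1}\cdots a_m^{s_m}\,h'\,h(k,l_0)\qquad\text{with }h'\in[\mathfrak h'].$$
So $(*)$ follows from (S2) and (S3).

By Lemma 5.4, $A$ is not $\mathfrak h$-tame. Hence some $a(k)\in[\mathfrak h]$ has $\lambda(a)\notin I$. The proper ideal $\{f:f\lambda(a)\in I\}$ has a common zero $z\in\mathbb C^r$. Fix a nonzero $q\in I\cap\mathbb Z[k]$.

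Apply Proposition 3.1(b) to a nonempty open set disjoint from $A$, with $P(b)=q(z+b)$. We obtain maps $\sigma_i$, with $b_i=b(\sigma_i)$, such that $\bigcap_i\sigma_i^{-1}A$ is not nil-dense and
$$q(z+b_i-b_{i'})\ne0\qquad(i\ne i').$$

By $(*)$, every $a'(k)\in[\mathfrak h^{\sigma_i}]$ with $\lambda(a')$ divisible by $q(k+b_i)$ is a frame for $\sigma_i^{-1}A$. So the translates of any one type have weakly tame intersection. By $(\mathrm I_1)$, for some type this intersection is not nil-dense.

Within that type, take a minimal subfamily whose intersection misses some nonempty nil-open set $Z$. Translate so that its first member is $\sigma_1=\mathrm{id}$; the common type is then $\mathfrak h$. With $i$ running over this subfamily, put
$$E=Z\cap\bigcap_{i\ge2}\sigma_i^{-1}A,\qquad q'=\prod_{i\ge2}q(k+b_i),\qquad a_0=a^{q'}.$$
The set $E$ is nonempty, disjoint from $A$, and split by $a_0^t$. Since $q'(z)\ne0$, we have $\lambda(a_0)\notin I$.

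Take $\omega_0\in E$. There are an open $B\ni\omega_0$ and a nil-open $Z'\ni(\omega_0,0)$ such that $a_0^t\omega\in E$ whenever $\omega\in B$ and $(\omega,t)\in Z'$. So $A^{a_0,Z'}$ is disjoint from $B$. Complete it outside $\operatorname{pr}Z'$. By Lemma 4.1 and $(*)$, the result is a good set with frame $a_0,a_1,\dots,a_m$. It misses the nonempty open set $B\cap\operatorname{pr}Z'$, so it is not dense.

This contradicts the maximality of $I$, and proves $\mathrm T(J)$ and Theorem 5.1. ∎

## 6. Proof of Theorem A

For $V\subset X$ write $\tilde V=\{\gamma\in G:\gamma x_0\in V\}$.

**Lemma 6.1.** *If $V$ is open and $\pi_\infty(V)$ is dense, then $\tilde V$ is nil-dense in $G$.*

*Proof.* Let $y_0$ be a point of a minimal $G$-nilsystem $N$, and let $L\subset X\times N$ be the orbit closure of $(x_0,y_0)$. By (F2), the fibre map $x\mapsto L_x$ is continuous and equivariant.

We claim that $L_{px_0}=pL_{x_0}$ for $p\in\beta G$. The inclusion $\supset$ is clear. Conversely, suppose $p'x_0=px_0$, and choose $q$ with $qpx_0=x_0$. On $N$ we have $p^{-1}p'=(qp)^{-1}qp'$, and by (F2) this map is induced by an element fixing $x_0$. So $p'y_0\in pL_{x_0}$.

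Hence $\{L_x:x\in X\}$ is a metrizable factor of the enveloping semigroup $E(N)\subset N^N$. A continuous map from a compact subset of a product to a metric space depends on countably many coordinates. So this system is a factor of an orbit closure in $N^{\mathbb N}$, and by (F1) it is an inverse limit of nilsystems. Thus $L_x$ depends only on $\pi_\infty(x)$.

It follows that the fibres over $\overline V$ cover $N$. By continuity, $L$ meets $V\times O$ for every nonempty open $O\subset N$. Now use Lemma 2.1. ∎

Fix an index $i$, open sets $W_j\subset X$ for $j\ne i$, and a nil-open set $Z\subset\mathbb Z^u$. Put $v_j=g_jg_i^{-1}$ and
$$E=\bigcup_{n\in Z}\ \bigcap_{j\ne i}v_j(n)^{-1}W_j.$$
An open set $W_i$ meets $E$ exactly when $Z$ meets $R(W_0,\dots,W_d)$.

The set $\tilde E$ is determined. Indeed, for $n_0\in Z$ choose $s$ such that $Z-n_0$ is $\mathrm{IP}^*_s$. Then (5.1) holds for $B=\{\gamma:v_j(n_0)\gamma x_0\in W_j\text{ for all }j\ne i\}$ and the polynomials
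$$v_j(n_0)^{-1}v_j(n_0+n_\alpha),\qquad j\neq i,\quad\emptyset\ne\alpha\subset[s].$$
These are letters because the groups $G_{ij}$ are ample.

Let $V=E\cup\pi_\infty^{-1}(X_\infty\setminus\overline{\pi_\infty E})$. By Lemma 6.1, $\tilde V$ is good. By Theorem 5.1, $V$ is dense in $X$. Consequently, every nonempty open subset of $\pi^{-1}(\pi E)$ meets $E$.

For an open set $U$ put $\hat U=\pi^{-1}(\operatorname{int}\pi U)$, and suppose that $E$ meets $\hat U$. Factor maps between minimal systems are semi-open, so $O=\operatorname{int}\pi(E\cap\hat U)$ is nonempty. Then $U\cap\pi^{-1}O$ is a nonempty open subset of $\pi^{-1}(\pi E)$, so $E$ meets $U$. We have proved the following replacement rule:

> If a nil-open set meets $R(W_0,\dots,\hat U,\dots,W_d)$, then it meets $R(W_0,\dots,U,\dots,W_d)$.

**(1)** Write $R_U$ and $R_V$ for the two sets in the statement. Applying the rule in each position shows that every nil-open set meeting $R_V$ meets $R_U$. In particular, if $R_V\ne\emptyset$, then $R_U$ is a nonempty return set, hence syndetic.

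Let $A$ be the union of $R_U$ and the complement of the nil-closure of $R_V$. This is a nil-dense return set. By Proposition 3.2, every finite intersection of translates of $A$ is a nonempty return set, hence syndetic. So the complement of $A$, which contains $R_V\setminus R_U$, is not piecewise syndetic.

**(2)** Apply the rule in positions $1,\dots,d$, with an arbitrary open set in position $0$. It shows that the open set $\bigcup_n\bigcap_{i\ge1}g_i(n)^{-1}U_i$ is dense in $\bigcup_n\bigcap_{i\ge1}g_i(n)^{-1}\hat U_i$. Let the $U_i$ run through a countable base. For $x$ outside a meagre set, the orbit $(g_i(n)x)_i$ then visits $\prod U_i$ whenever it visits $\prod\hat U_i$. Since $\pi$ is open, $\hat U_i=\pi^{-1}\pi U_i$, and (2) follows.

**(3)** This follows from (1) with $\pi=\pi_\infty$. ∎

## 7. Proofs of Theorems B and C

We may assume $g_i(0)=e$. Joint transitivity passes to inverse limits. So, by Theorem A(3), the sufficiency statements reduce to nilsystems.

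**Lemma 7.1.** *Suppose $g_1,\dots,g_d$ are not jointly transitive on a connected minimal nilsystem $Y$. Then $Y$ has a torus factor on which $G$ acts by affine maps with simultaneously unipotent linear parts, and there are characters $\chi_i$ of this torus, not all trivial, such that*
$$\prod_i\chi_i(g_i(n)y)=\prod_i\chi_i(y)\qquad\text{for all }n,y.\tag{7.1}$$

*Proof.* Write $Y=L/\Lambda$ and take the torus $[L^\circ,L^\circ]\backslash Y$. The action on it has the stated form because $L=L^\circ\Lambda$ is nilpotent. By Leibman's theorem [L2], a polynomial orbit in a connected nilmanifold is dense if and only if its image in this maximal factor torus is dense. Apply this to $Y^d$.

By Weyl's theorem, for each $y$ in a nonempty open subset of the torus, some nontrivial tuple of characters satisfies (7.1) for all $n$. For a fixed tuple, the set of such $y$ is empty or a coset of a closed subgroup. By Baire's theorem one of these cosets has interior, so it is the whole torus. ∎

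### Proof of Theorem B

**(a) implies (b).** Transitivity of the differences is clear. Given nonempty open sets $U_i,V_i$, minimality gives $c_i\in G$ with $U=\bigcap c_i^{-1}U_i\ne\emptyset$. Since $G$ is abelian, any $n\in R(U,c_1^{-1}V_1,\dots,c_d^{-1}V_d)$ satisfies $g_i(n)U_i\cap V_i\ne\emptyset$ for all $i$.

**(b) implies (c).** All $G_{ij}$ are transitive, and a transitive sequence of translations of a compact group is dense.

**(c) implies (a).** Let $Y$ be a nilsystem factor of $X$, and let $\kappa$ be the map onto its maximal equicontinuous factor. Suppose that $R(U_0,\dots,U_d)=\emptyset$, where each $U_i$ is a nonempty open subset of a component $Y_i$ of $Y$. The components have a common stabilizer $G'$ of finite index. Choose $M\ge1$ such that
$$g_i'(n)=g_i(n_0)^{-1}g_i(n_0+Mn)\in G'\qquad\text{for all }n_0,n,i.$$

Consider an $n_0$ with $g_i(n_0)Y_0=Y_i$ for all $i$. The $g_i'$ are not jointly transitive on the connected minimal nilsystem $(Y_0,G')$. By Lemma 7.1, the tuples satisfying (7.1) for the $g_i'$ form a nontrivial group. Since $G'$ is abelian, this group is invariant under the linear parts of $G'$. These are simultaneously unipotent, so they fix a nontrivial tuple.

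The entries of that tuple are $G'$-eigenfunctions, so they factor through $\kappa$. Fix $y\in Y_0$. The points $(\kappa(g_i(n)y))_i$ with $n\equiv n_0\pmod M$ therefore lie in a proper closed coset inside the connected open set $\prod_{i\geq1}\kappa(Y_i)$. Such a coset is nowhere dense. Residue classes that fail the condition on $n_0$ miss this open set. There are finitely many classes, so the orbit is not dense in $\kappa(Y)^d$. This contradicts (c).

**The point-distal case.** Suppose that the product is transitive. To obtain (c), it suffices to show that $H=G_{ij}$ is transitive for distinct $i,j\ge1$.

The map $x\mapsto\overline{Hx}$ is equivariant and lower semicontinuous. The closure of its graph over its continuity points is a minimal almost one-to-one extension of $X$, hence point-distal. The second projection of this extension is a point-distal system on which $H$ acts trivially. If $H$ is not transitive, that system is nontrivial. By Veech [V] it then has a nontrivial equicontinuous factor, which is also a factor of $X$. On this factor $g_i=g_j$, which contradicts transitivity of the product. ∎

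### Proof of Theorem C

Let $G$ be a free nilpotent group on generators $T_1,\dots,T_d$, of large enough step, and assume $p_i(0)=0$. The image of $G_{ij}$ in the abelianization of $\langle T_i,T_j\rangle$ has finite index, where $T_0=e$. By nilpotency, $G_{ij}$ has finite index in $\langle T_i,T_j\rangle$, so it is ample. Every nilsystem factor is connected, by total minimality. It remains to exclude (7.1).

Write characters additively. Let $A_i$ be the action of the linear part of $T_i$ on the rational span of the characters. Choose a flag $0=W_0\subset W_1\subset\cdots$ exhausting this space, with $(A_i-1)W_m\subset W_{m-1}$ for all $i$. Equation (7.1) gives
$$\sum_i(A_i^{p_i(n)}-1)\chi_i=0.$$
If all $(A_i-1)\chi_i$ lie in $W_m$, then $\sum_ip_i(n)(A_i-1)\chi_i\in W_{m-1}$ for every $n$. By independence of the $p_i$, all $(A_i-1)\chi_i$ lie in $W_{m-1}$. Hence they all vanish.

So $\chi_i$ is an eigenfunction of $T_i$, with eigenvalue $e^{2\pi\sqrt{-1}\,\theta_i}$, say. Now (7.1) gives $\sum_i\theta_ip_i(n)\in\mathbb Z$ for all $n$, and independence forces every $\theta_i$ to be rational. By total minimality every $\chi_i$ is trivial, a contradiction. ∎
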